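\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=14.5cm,totalheight=22cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathbb H}
\newcommand{\Pp}{\mathbb P}
\newcommand{\p}{\mathbf P}
\newcommand{\g}{\mathfrak g}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Area}{Area}

\title[Hyperconvex spheres]{Hyperconvex spheres and higher higher Teichm\"uller spaces of arbitrarily large rank}
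\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be the reflection group of a compact Coxeter polyhedron in $\h^3$. For every $n\ge2$, the irreducible action of $\SL(2,\C)$ on $\C^n=\R^{2n}$ gives a representation of $\Gamma$ in $\PGL(2n,\R)$. We prove that its entire connected component consists of Anosov representations, which are discrete and faithful. This produces components of positive dimension containing Zariski dense representations in groups locally isomorphic to $\SL(2n,\R)$, $\mathrm{Sp}(4k,\R)$ and $\mathrm{SO}(2k+1,2k+1)$. The anti-de Sitter and convex projective components are the smallest members of this family. The proof uses a notion of hyperconvexity for two-spheres of planes, together with the para-complex structures defined by the reflections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

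\noindent The Hitchin components of a closed surface group consist entirely of discrete and faithful representations (\cite{Lab}), and they exist in every rank. Wienhard asked for which groups of higher dimension a similar phenomenon occurs (\cite{Wie}). Such components are now called \emph{higher higher Teichm\"uller spaces}. The interesting ones have positive dimension modulo conjugation and contain Zariski dense representations.

To our knowledge, two families are known for cocompact lattices of $\Isom(\h^p)$ with $p\ge3$. The first consists of holonomies of convex projective structures in $\PGL(p+1,\R)$ (Koszul \cite{Kos}, Benoist \cite{Ben}). The second consists of $\h^{p,q}$-convex cocompact representations in $\mathrm{PO}(p,q+1)$ (Barbot \cite{Bar} for $q=1$, Beyrer--Kassel \cite{BK} in general; see also \cite{SST}). For $p=3$ all these groups have real rank at most three. Rungi and Tamburelli (\cite{RT}) suggested that para-complex geometry might lead to further examples in special linear groups.

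In this article we construct new families, of unbounded rank, for cocompact reflection groups of $\h^3$. The mechanism is para-complex, although it is not the Plateau problem proposed in \cite{RT}. A reflection acts as a para-complex structure on $\R^{2n}$, and its centralizer acts on the two eigenspaces by a pair of Hitchin representations.

\subsection{Hyperconvex spheres}
Let $V$ be a real vector space of dimension $2n\ge4$ and let $S^2=\partial_\infty\h^3$. A continuous map $\xi:S^2\to\Gr_2(V)$ defines a plane bundle over $S^2$, and every $\eta\in V^*$ restricts to a section of the dual bundle. We call $\xi$ \emph{hyperconvex} if these sections vanish like complex polynomials of degree $n-1$: for $\eta\ne0$ the zeros are isolated, their indices are positive, and the indices add up to $n-1$. A representation is \emph{hyperconvex} if it admits such an equivariant map.

The model is the representation
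\[
\iota:\Isom(\h^3)\longrightarrow\PGL(2n,\R)
\]
on $\Sym^{n-1}\C^2$, viewed as a real vector space, together with the complex Veronese curve.

\begin{main}[Theorems \ref{thm:anosov} and \ref{thm:open}]\label{A}
Let $\Gamma<\Isom(\h^3)$ be a cocompact lattice. Every hyperconvex representation $\Gamma\to\PGL(2n,\R)$ is discrete, faithful, and Anosov with respect to flags of subspaces of dimensions $2,4,\dots,2n-2$. Hyperconvex representations form an open subset of $\Hom(\Gamma,\PGL(2n,\R))$.
\end{main}

\subsection{The role of reflections}
Our main result says that, for reflection groups, hyperconvex representations cannot degenerate inside the representation space.

\begin{main}[Theorem \ref{thm:closed}]\label{B}
Let $\Gamma$ be the reflection group of a compact Coxeter polyhedron in $\h^3$ and let $n\ge2$. Hyperconvex representations form a union of connected components of $\Hom(\Gamma,\PGL(2n,\R))$. In particular, every representation in the component of $\iota|_\Gamma$ is Anosov, discrete and faithful.
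\end{main}

No irreducibility assumption is made on limits. Along the circle at infinity of a mirror, a hyperconvex sphere is the direct sum of two Hitchin limit curves, and these converge whenever the representations do. The difficulty is to control the sphere between the circles, where the zeros of a section could spread out along a continuum. We rule this out by an extremal property of pairs of functions with interlacing zeros (Lemma \ref{lem:extremal}).

\subsection{Higher higher Teichm\"uller theory}
The image of $\iota$ lies in a subgroup $G_n<\PGL(2n,\R)$ of real rank $n$. Its Lie algebra is $\mathfrak{sp}(2n,\R)$ for even $n$ and $\mathfrak{so}(n,n)$ for odd $n$. By Theorem \ref{B}, the component of $\iota|_\Gamma$ in $\Hom(\Gamma,G_n)$ also consists of hyperconvex representations. Let $\mathcal T_n(\Gamma)$ be its image in $\Hom(\Gamma,G_n)/G_n$. We say that a representation is \emph{Zariski dense} in a group if its Zariski closure has the full Lie algebra.

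\begin{main}[Theorem \ref{thm:dimension} and Proposition \ref{prop:dense}]\label{C}
Let $\Gamma$ be the reflection group of a compact Coxeter polyhedron $P\subset\h^3$. There is a constant $C_P$ such that for every even $n$
\[
\dim\mathcal T_n(\Gamma)\ \ge\ \frac{\Area(\partial P)}{4\pi}\,n-C_P .
\]
If $P$ is right-angled with $f$ faces, the dimension is at least $n(f-4)/2$. All representations in $G_n$ close to $\iota|_\Gamma$ and not conjugate to it are Zariski dense in $G_n$.
\end{main}

Thus every such group, even that of a tetrahedron, has higher higher Teichm\"uller spaces of arbitrarily large rank and dimension. The orthogonal and special linear groups occur as well.

\begin{main}[Theorem \ref{thm:bending}]\label{D}
For every $d\ge2$ there is a cocompact right-angled reflection group $\Gamma<\Isom(\h^3)$ with the following property. For every $n\ge2$, and for both $G=G_n$ and $G=\PGL(2n,\R)$, some connected component of $\Hom(\Gamma,G)$ consists of hyperconvex representations and contains a $d$-parameter family of pairwise non-conjugate Zariski dense representations.
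\end{main}

Because of the isomorphisms $\mathfrak{sp}(4,\R)\cong\mathfrak{so}(3,2)$ and $\mathfrak{sl}(4,\R)\cong\mathfrak{so}(3,3)$, the groups $G_2$, $\PGL(4,\R)$ and $G_3$ give cases of the theorems of Barbot, Beyrer--Kassel and Benoist, respectively. As far as we know, all the other groups are new.

\subsection{Related work}
Hyperconvexity for curves is due to Labourie (\cite{Lab}) and Guichard (\cite{Gui}), and Theorem \ref{A} is modelled on their results. Transversality conditions for triples, such as \eqref{eq:triple} below, were studied for general hyperbolic groups by Pozzetti--Sambarino--Wienhard (\cite{PSW}). For $n=2$, hyperconvex spheres correspond to the great circle fibrations of $S^3$ studied by Gluck--Warner (\cite{GlW}). Coxeter groups were used to construct anti-de Sitter examples by Lee--Marquis (\cite{LM}). The rigidity and Anosov properties of cyclic Higgs bundles, which are the main objects of \cite{RT}, have recently been studied in \cite{CTW,LZ,BDL}. Those papers concern surface groups.

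The reflections are essential to our proof of closedness. We expect Theorem \ref{B} to hold for torsion-free lattices too, but for them we only prove Theorem \ref{A}.

\section{Hyperconvex spheres}

\noindent In this section $\Gamma<\Isom(\h^3)$ is any cocompact lattice. We attach a divisor to each linear form and use it to obtain the Anosov property. We then show that hyperconvexity is stable.

\subsection{Definition and first properties}
Given a continuous map $\xi:S^2\to\Gr_2(V)$ and $\eta\in V^*$, let $s_\eta(x)=\eta|_{\xi(x)}$. This is a section of the dual plane bundle $\xi^*$.

\begin{defi}
The map $\xi$ is \emph{hyperconvex} if $\xi^*$ can be oriented so that its Euler number is $n-1$ and, for every $\eta\ne0$, all zeros of $s_\eta$ are isolated and have positive index. A representation $\rho:\Gamma\to\PGL(V)$ is \emph{hyperconvex} if there is a $\rho$-equivariant hyperconvex map.
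\end{defi}

We will often use the argument principle: if two sections with isolated zeros do not vanish on the boundary of a region, then the difference of their total indices in the region is the winding number of one relative to the other along the boundary.

For hyperconvex $\xi$, the zeros of $s_\eta$ counted with their indices form an effective divisor $\divi(\eta)$ of degree $n-1$. By the argument principle and the positivity of the indices,
\[
\divi:\Pp(V^*)\longrightarrow\Sym^{n-1}(S^2)
\]
is continuous. Since no non-zero form has $n$ zeros,
\begin{equation}\label{eq:direct}
\xi(x_1)\oplus\dots\oplus\xi(x_n)=V\qquad\text{for distinct }x_1,\dots,x_n .
\end{equation}

Suppose $\xi$ is any continuous equivariant map with non-zero Euler number. A linear lift of $\rho(\gamma)$ is a bundle automorphism covering $\gamma$, so it preserves the orientation of the fibres exactly when $\gamma$ preserves that of $S^2$. Indices are therefore $\Gamma$-invariant. In particular $\divi$ is equivariant.

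\begin{example}\label{ex:veronese}
Let $V=\Sym^{n-1}\C^2$. Denote by $J$ multiplication by $i$ and by $\sigma$ complex conjugation. For $g\in\SL(2,\C)$, let $\iota$ send the isometry $z\mapsto g\cdot z$ to $\Sym^{n-1}(g)$, and the isometry $z\mapsto g\cdot\bar z$ to $\Sym^{n-1}(g)\sigma$. The map $\xi([u])=\C u^{n-1}$ is $\iota$-equivariant. Every real form is the real part of a unique complex form, and this identifies the $s_\eta$ with the holomorphic sections of $\mathcal O(n-1)$. Hence $\iota|_\Gamma$ is hyperconvex.
\end{example}

\subsection{The Anosov property}
Write $\gamma_i\to(a,b)$ if $\gamma_i$ converges to the constant map $a$, locally uniformly on $S^2\setminus\{b\}$. In this case $\gamma_i^{-1}\to(b,a)$. Every sequence of distinct elements of $\Gamma$ has such a subsequence. Since $\Gamma$ acts cocompactly on triples of distinct points, we have:

\begin{itemize}
\item[(Z)] If $y_i\to x$ and $y_i\ne x$, then along a subsequence there are $\gamma_i\in\Gamma$ and distinct points $x',y',z'$ with $\gamma_ix\to x'$, $\gamma_iy_i\to y'$ and $\gamma_i\to(z',x)$.
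\end{itemize}

We say that $\rho$ is \emph{Anosov} if it is Anosov with respect to flags of dimensions $2,4,\dots,2n-2$. We use the following characterization (\cite[Theorem 1.3]{GGKW}, \cite{KLP}). The representation $\rho$ is Anosov if and only if there are continuous equivariant \emph{limit maps} $\xi^k:S^2\to\Gr_{2k}(V)$, for $1\le k\le n-1$, such that:
\begin{itemize}
\item[(A1)] $\xi^k(x)\oplus\xi^{n-k}(y)=V$ for $x\ne y$;
\item[(A2)] if $\gamma_i\to(a,b)$, then $\rho(\gamma_i)W\to\xi^k(a)$, locally uniformly in the complement $W$ of $\xi^{n-k}(b)$.
\end{itemize}
Anosov representations of any type have discrete image and finite kernel. They form an open set on which the limit maps vary continuously in the uniform topology (\cite{Lab,GW}). We set $\xi^0=0$ and $\xi^n=V$, and we write $W^\perp\subset V^*$ for the annihilator of $W$.

The next criterion will be applied twice. The argument for linearity goes back to Selgrade's work on attractors of linear flows (\cite{Sel}).

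\begin{prop}\label{prop:criterion}
Let $\rho:\Gamma\to\PGL(V)$ be a representation and let $\delta:\Pp(V^*)\to\Sym^{n-1}(S^2)$ be continuous and equivariant. Assume that for all $x\in S^2$ and $1\le k\le n-1$ the set
\[
X_k(x)=\{[\eta]\ |\ \delta(\eta)\ge kx\}
\]
contains the projectivization of a subspace of dimension $2n-2k$. Then $\rho$ is Anosov and $X_k(x)=\Pp(\xi^k(x)^\perp)$.
\end{prop}

\begin{proof}
The following properties hold:
\begin{itemize}
\item[(a)] the condition $[\eta]\in X_k(x)$ is closed in $(x,[\eta])$;
\item[(b)] $X_k(x)\cap X_{n-k}(y)=\emptyset$ for $x\neq y$;
\item[(c)] if $\gamma_i\to(a,b)$ and $[\eta_i]\to[\eta]\notin X_{n-k}(b)$, then all accumulation points of $\gamma_i[\eta_i]$ lie in $X_k(a)$.
\end{itemize}
Indeed, (a) follows from continuity, (b) holds because the degree is $n-1$, and in (c) at least $k$ points of $\delta(\eta)$, counted with multiplicity, are different from $b$.

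We show that $X=X_{n-k}(b)$ is a projective subspace. Otherwise some projective line $L\not\subset X$ meets $X$ in two points. Then $L\setminus X$ is a non-empty open subset of $L$. By (Z) we can choose $\gamma_i\to(a,b)$ with $\gamma_ib\to b'\ne a$. The images of points of $L\cap X$ accumulate in $X_{n-k}(b')$, and those of points of $L\setminus X$ accumulate in $X_k(a)$. These two closed sets are disjoint.

After scaling and passing to a subsequence, the restrictions of $\gamma_i$ to the plane underlying $L$ converge to a non-zero linear map $T$. If $T$ has rank one, the images of all points of $L$ but one have the same limit, which then lies in both sets. If $T$ has rank two, the connected set $T(L)$ is covered by the two sets and meets both. Each case is impossible.

By (b) and the hypothesis, $X_k(x)=\Pp(\xi^k(x)^\perp)$ for a subspace $\xi^k(x)$ of dimension exactly $2k$. The maps $\xi^k$ are equivariant, and they are continuous by (a). Property (b) gives (A1). If $W$ is a complement of $\xi^{n-k}(b)$, then $\Pp(W^\perp)$ misses $X_{n-k}(b)$, so (c) gives (A2).
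\end{proof}

\begin{theorem}\label{thm:anosov}
A hyperconvex representation is Anosov, discrete and faithful. Its hyperconvex map is $\xi^1$, and $\divi(\eta)\ge kx$ if and only if $\eta$ annihilates $\xi^k(x)$.
\end{theorem}

\begin{proof}
Take $\delta=\divi$. Let distinct points $x_1,\dots,x_k$ tend to $x$. By \eqref{eq:direct} the annihilator of $\xi(x_1)\oplus\dots\oplus\xi(x_k)$ has dimension $2n-2k$. By continuity of $\divi$, the projectivization of any limit of these annihilators lies in $X_k(x)$. So Proposition \ref{prop:criterion} applies. An element of the kernel acts trivially on $S^2$, since $\xi$ is injective, and is therefore trivial.
\end{proof}

\subsection{Stability under deformation}

\begin{theorem}\label{thm:open}
Hyperconvex representations form an open subset of $\Hom(\Gamma,\PGL(V))$.
\end{theorem}

\begin{proof}
Let $\rho_0$ be hyperconvex. By Theorem \ref{thm:anosov} its limit maps satisfy
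\begin{equation}\label{eq:triple}
\xi^k(x)\oplus\xi^1(y)\oplus\xi^{n-1-k}(z)=V
\end{equation}
for distinct $x,y,z$ and $0\le k\le n-1$. Since $\Gamma$ is cocompact on triples, every $\rho$ close to $\rho_0$ is Anosov and satisfies \eqref{eq:triple}. From now on $\xi^k$ denotes the limit maps of $\rho$. The dual bundle of $\xi=\xi^1$ inherits an orientation with Euler number $n-1$.

For $x\ne z$ consider the plane
\[
E_k(x,z)=\big(\xi^k(x)\oplus\xi^{n-1-k}(z)\big)^\perp .
\]
If $0\ne\eta\in E_k(x,z)$, then $s_\eta$ has no zero outside $\{x,z\}$, by \eqref{eq:triple}. Its index at $x$ is therefore constant on the connected space of all such $(x,z,\eta)$. This index is $k$ for $\rho_0$, hence also for $\rho$ close to $\rho_0$.

Now let $\eta\ne0$ be arbitrary and let $x$ be a zero of $s_\eta$. Let $k\ge1$ be the largest integer such that $\eta$ annihilates $\xi^k(x)$. Take any sequence $y_i\to x$ with $y_i\neq x$, and apply (Z). We may assume $\gamma_i[\eta]\to[\eta']$. By continuity $\eta'$ annihilates $\xi^k(x')$. Since $\eta$ does not annihilate $\xi^{k+1}(x)$, its kernel contains a complement of $\xi^{k+1}(x)$. By (A2), $\eta'$ annihilates $\xi^{n-1-k}(z')$. Thus $\eta'\in E_k(x',z')$.

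It follows that $s_{\eta'}(y')\ne0$, so the $y_i$ cannot all be zeros of $s_\eta$. Hence $x$ is an isolated zero. Let $O$ be a closed disc around $x'$ that does not contain $z'$. For large $i$ the section $s_{\gamma_i\eta}$ has total index $k$ in $O$, as $s_{\eta'}$ does. The discs $\gamma_i^{-1}O$ contain $x$ and shrink to it. So $s_\eta$ has index $k>0$ at $x$.
\end{proof}

\section{Reflection groups and para-complex structures}

\noindent From now on $\Gamma$ is the reflection group of a compact Coxeter polyhedron $P$. This section is devoted to the proof of Theorem \ref{B}. We first describe hyperconvex spheres along the fixed circles of reflections. We then prove two lemmas on interlacing zeros and use them to show that the divisor maps are equicontinuous.

\subsection{Mirrors and Hitchin representations}
A \emph{mirror} is the circle in $S^2$ fixed by a reflection of $\Gamma$. A \emph{mirror disc} is an open disc bounded by a mirror.

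\begin{lemma}\label{lem:small}
Every point of $S^2$ lies in mirror discs of arbitrarily small diameter.
\end{lemma}

\begin{proof}
Join an interior point $o$ of $P$ to the given point by a geodesic ray. The chambers are compact, so the ray crosses infinitely many reflection planes transversely. These planes form a locally finite family, so their distances from $o$ tend to infinity. Take the discs on their far sides.
\end{proof}

Let $W$ be a real vector space of dimension $n$ and let $C$ be a circle. A continuous curve $\ell:C\to\Pp(W)$ is called \emph{Frenet} if there are complete flags $\ell=\ell^1\subset\dots\subset\ell^n=W$ along it such that:
\begin{itemize}
\item[(F1)] the sum $\ell^{a_1}(t_1)+\dots+\ell^{a_s}(t_s)$ is direct when the $t_i$ are distinct and $\sum a_i\le n$;
\item[(F2)] if distinct points $t_1,\dots,t_a$ tend to $t$, then $\ell(t_1)\oplus\dots\oplus\ell(t_a)\to\ell^a(t)$.
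\end{itemize}
Hitchin representations of a closed oriented surface group in $\mathrm{PSL}(W)$ form a union of connected components of the representation space. By Labourie (\cite{Lab}), they are Anosov with respect to complete flags and their limit curves in $\Pp(W)$ are Frenet. By Guichard (\cite{Gui}), a representation is Hitchin if it has a continuous equivariant curve in $\Pp(W)$ whose values at any $n$ distinct points span $W$. That curve is then the limit curve, since it sends attracting fixed points to attracting lines.

\begin{defi}
A \emph{Frenet pair} on $C$ consists of a splitting $V=V_+\oplus V_-$ into subspaces of dimension $n$, two Frenet curves $\ell_\pm:C\to\Pp(V_\pm)$, and an orientation of the dual of the plane bundle $\ell_+\oplus\ell_-$.
\end{defi}

Such a splitting is the same as a linear para-complex structure on $V$, and $\ell_+\oplus\ell_-$ is a curve of para-complex lines.

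\begin{prop}\label{prop:pairs}
The restriction of an equivariant hyperconvex map to a mirror is a Frenet pair. Suppose that hyperconvex representations $\rho_j$, with maps $\xi_j$, converge in $\Hom(\Gamma,\PGL(V))$. Then, along a subsequence, the restriction of $\xi_j$ to each mirror converges uniformly, with its splitting and orientation, to a Frenet pair.
\end{prop}

\begin{proof}
Let $r$ be the reflection in a mirror $C$, and let $\rho$ be hyperconvex with map $\xi$. Lift $\rho(r)$ to a linear map $\p$ with $\p^2=\pm\mathrm{Id}$. For $t\in C$, the map $\p$ preserves $\xi(t)$ and reverses its orientation. Hence $\p^2=\mathrm{Id}$ and $\xi(t)=\ell_+(t)\oplus\ell_-(t)$, where $\ell_\pm(t)$ is a line in the eigenspace $V_\pm$. By \eqref{eq:direct}, $\dim V_\pm=n$ and the values of $\ell_\pm$ at any $n$ distinct points span $V_\pm$.

The centralizer of $r$ acts cocompactly on the plane bounded by $C$. Choose a closed orientable surface subgroup $\Gamma_C$ of finite index in it. The centralizer of $[\p]$ in $\PGL(V)$ has finitely many components, and a finitely generated group has finitely many subgroups of a given index. So we can choose $\Gamma_C$, independently of $\rho$, with $\rho(\Gamma_C)$ in the identity component of this centralizer. We get representations $\Gamma_C\to\mathrm{PSL}(V_\pm)$ for which $\ell_\pm$ are equivariant. They are Hitchin, with Frenet limit curves $\ell_\pm$.

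Now consider the sequence $\rho_j$. Along a subsequence the involutions $\p_j$ converge, and so do their eigenspaces. After conjugating by elements tending to the identity, we obtain two convergent sequences of Hitchin representations on fixed spaces. Their limits are Hitchin, so the limit curves converge uniformly to Frenet curves. There are two possible orientations and countably many mirrors, so a diagonal argument concludes the proof.
\end{proof}

\subsection{Interlacing}
Fix a Frenet pair on the oriented boundary $C$ of a disc $D$. Along $C$ we write $s_\eta=(f_+,f_-)$, where $f_\pm=\eta|_{\ell_\pm}$. By (F1), $f_\pm$ has at most $n-1$ zeros unless $\eta|_{V_\pm}=0$. In particular $s_\eta$ has finitely many zeros on $C$ if $\eta\ne0$.

If $s_\eta$ has no zero on $C$, let $c_D(\eta)$ be the number of half-turns that it makes relative to the line field $\{f_+=0\}$. The transverse line field $\{f_-=0\}$ gives the same number. If $f_+\equiv0$, then $c_D(\eta)=0$. Otherwise each zero of $f_+$ contributes $-1$, $0$ or $1$ to $c_D(\eta)$.

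\begin{defi}
The form $\eta$ is \emph{$D$-interlacing} if $s_\eta$ has no zero on $C$ and $c_D(\eta)=-(n-1)$.
\end{defi}

Equivalently, $f_+$ has exactly $n-1$ zeros, and at each of them $s_\eta$ is non-zero and crosses the line $\{f_+=0\}$ clockwise. The same description holds with $f_-$ in place of $f_+$. The first lemma is a version of the Hermite--Biehler theorem.

\begin{lemma}\label{lem:count}
Let $\xi$ be an equivariant hyperconvex map and let $D$ be a mirror disc. If $s_\eta$ has no zero on $\partial D$, then its total index $N_D(\eta)$ in $D$ satisfies
\[
2N_D(\eta)=n-1+c_D(\eta).
\]
In particular, $\eta$ is $D$-interlacing if and only if $s_\eta$ has no zero in $\overline D$.
\end{lemma}

\begin{proof}
By the argument principle, $2N_D(\eta)-c_D(\eta)$ does not depend on $\eta$. The form $\eta\circ\p$ has components $(f_+,-f_-)$, and its divisor is the mirror image of $\divi(\eta)$. Therefore
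\[
2N_D(\eta)-c_D(\eta)=2\big(n-1-N_D(\eta)\big)+c_D(\eta).\qedhere
\]
\end{proof}

The next two lemmas hold for any Frenet pair. The first is the convexity argument familiar from Kharitonov's theorem on stable polynomials (\cite{Kha}).

\begin{lemma}\label{lem:four}
Let $\lambda=\lambda_++\lambda_-\in V_+^*\oplus V_-^*$. If the four forms $\eta\pm\lambda_+\pm\lambda_-$ are $D$-interlacing, then so is $\eta$.
\end{lemma}

\begin{proof}
Once $f_+$ is fixed, the interlacing condition prescribes the sign of $f_-$ at each zero of $f_+$. It is thus a convex condition on $f_-$. So both $\eta+\lambda_+$ and $\eta-\lambda_+$ are interlacing. Now exchange the roles of $f_+$ and $f_-$.
\end{proof}

Let $I$ be an oriented arc on which $s_{\eta'}$ and $s_{\eta''}$ do not vanish, and suppose they do not point in opposite directions at its endpoints. We denote by $w_I(\eta'',\eta')$ the algebraic number of times that the angle from $s_{\eta'}$ to $s_{\eta''}$ passes through $\pi$ along $I$. On a closed curve this is the relative winding number.

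\begin{lemma}\label{lem:extremal}
Let $\eta\ne0$. Around the zeros of $s_\eta$ on $C$ there are arbitrarily short disjoint closed arcs, and there is a neighbourhood $\mathcal U$ of $\eta$, with the following property. If $\eta'\in\mathcal U$ is $D$-interlacing and $\eta''\in\mathcal U$ has no zero on $C$, then
\[
w_I(\eta'',\eta')\ge0
\]
for each of these arcs $I$, oriented as part of $\partial D$.
\end{lemma}

\begin{proof}
By symmetry we may assume $f_+\not\equiv0$. Let $t_1,\dots,t_s$ be the zeros of $f_+$; they include the zeros of $s_\eta$. Let $a_i$ be the largest integer such that $\eta$ annihilates $\ell_+^{a_i}(t_i)$. By (F1) we have $\sum a_i\le n-1$. Choose disjoint closed arcs $I_i$ around the $t_i$.

For forms close enough to $\eta$, the first component has no zero outside the interiors of these arcs, and it has at most $a_i$ zeros in $I_i$. Otherwise a sequence of forms converging to $\eta$ would annihilate $\ell_+$ at $a_i+1$ distinct points tending to $t_i$. By (F2), $\eta$ would then annihilate $\ell_+^{a_i+1}(t_i)$.

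The first component of $s_{\eta'}$ has $n-1$ zeros. It must therefore have exactly $a_i$ zeros in $I_i$, all of them clockwise crossings. So along $I_i$ the algebraic number of crossings of the line $\{f_+=0\}$ is $-a_i$ for $s_{\eta'}$, and at least $-a_i$ for $s_{\eta''}$. At each endpoint of $I_i$ the two sections lie on the same side of this line. Hence the difference of the two crossing numbers is $2w_{I_i}(\eta'',\eta')$.
\end{proof}

\subsection{Closedness}
Let $\rho_j\to\rho$, where $\rho_j$ is hyperconvex with map $\xi_j$ and divisor map $\divi_j$. Pass to the subsequence given by Proposition \ref{prop:pairs}. Each mirror carries a limiting Frenet pair. The limiting oriented planes agree at points where two mirrors meet, since they are pointwise limits of the $\xi_j$. Until further notice, $s_\eta$ and the word \emph{interlacing} refer to these limiting pairs. Uniform convergence and Lemma \ref{lem:count} give:

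\begin{itemize}
\item[$(*)$] Let $D$ be a mirror disc and suppose that $s_\eta$ has no zero on $\partial D$. There are $j_0$ and a neighbourhood $\mathcal U$ of $\eta$ such that, for all $j\ge j_0$ and $\eta'\in\mathcal U$, the divisor $\divi_j(\eta')$ misses $\overline D$ if and only if $\eta$ is $D$-interlacing.
\end{itemize}

We call $\eta$ \emph{generic} if $s_\eta$ has no zero on any mirror. For a single mirror this condition is open. It is also dense: one first arranges $f_+\not\equiv0$, and then perturbs $f_-$ so that it does not vanish at the finitely many zeros of $f_+$. Generic forms are therefore a dense $G_\delta$ subset of $V^*$.

\begin{prop}\label{prop:finite}
For every $\eta\ne0$ there is a finite set $\Sigma\subset S^2$ such that each $x\notin\Sigma$ lies in a mirror disc $B_0$ for which $\eta$ is $B_0$-interlacing.
\end{prop}

\begin{proof}
The statement concerns only the limiting pairs, so we may pass to further subsequences. Choose generic forms $\eta_i\to\eta$. We may assume that $\divi_j(\eta_i)\to\Delta_i$ as $j\to\infty$ for each $i$, and that $\Delta_i\to\Delta$. Let $\Sigma$ be the support of $\Delta$, and fix $x\notin\Sigma$.

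\smallskip\noindent\underline{\emph{Choice of a region.}}
By Lemma \ref{lem:small} there are mirror discs with $x\in B_0$, $\overline{B_0}\subset B$ and $\overline B\cap\Sigma=\emptyset$. Let $t_1,\dots,t_s$ be the zeros of $s_\eta$ on $\partial B$. Choose small mirror discs $D_\alpha\ni t_\alpha$ whose closures are pairwise disjoint and miss $\overline{B_0}\cup\Sigma$. Put
\[
R=B\setminus\big(\overline{D_1}\cup\dots\cup\overline{D_s}\big).
\]
This region contains $\overline{B_0}$. All zeros of $s_\eta$ on $\partial R$ lie in the open arcs $\partial D_\alpha\cap B$.

Apply Lemma \ref{lem:extremal} to each $D_\alpha$. We get short arcs $I\subset\partial D_\alpha\cap B$ around these zeros, and a common neighbourhood $\mathcal U$ of $\eta$. On the rest of $\partial R$ the section $s_\eta$ is bounded away from zero. After shrinking $\mathcal U$, no two sections coming from $\mathcal U$ vanish or point in opposite directions there.

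\smallskip\noindent\underline{\emph{A reference form.}}
Take $\eta'=\eta_i$ with $i$ so large that $\eta'\in\mathcal U$ and $\Delta_i$ misses $\overline B\cup\bigcup_\alpha\overline{D_\alpha}$. For large $j$ the divisor $\divi_j(\eta')$ misses this set too. By $(*)$, $\eta'$ is $D_\alpha$-interlacing for every $\alpha$.

\smallskip\noindent\underline{\emph{Comparison.}}
Let $\eta''\in\mathcal U$ be any generic form, and let $N^j_R$ denote the degree of the part of $\divi_j$ lying in $R$. The curve $\partial R$ runs through each arc $I$ in the direction opposite to that of $\partial D_\alpha$. For large $j$, the argument principle and uniform convergence on $\partial R$ give
\[
N_R^j(\eta'')=N_R^j(\eta')-\sum_I w_I(\eta'',\eta')\le0 .
\]
Since $\divi_j(\eta'')$ is effective, it misses $R$, and hence $\overline{B_0}$. By $(*)$, $\eta''$ is $B_0$-interlacing.

This holds for every generic $\eta''\in\mathcal U$. By Baire's theorem there is a form $\lambda$, decomposed according to the splitting of $\partial B_0$, such that the four forms $\eta\pm\lambda_+\pm\lambda_-$ are generic and lie in $\mathcal U$. Lemma \ref{lem:four} shows that $\eta$ is $B_0$-interlacing.
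\end{proof}

\begin{theorem}\label{thm:closed}
Hyperconvex representations of $\Gamma$ form an open and closed subset of $\Hom(\Gamma,\PGL(V))$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:open} it suffices to show that the limit $\rho$ is hyperconvex.

We first prove that the maps $\divi_j$ are equicontinuous. Fix $\eta\ne0$ and let $\Sigma$ be given by Proposition \ref{prop:finite}. Take disjoint open discs of small radius $\varepsilon$ around the points of $\Sigma$. Their complement is covered by finitely many mirror discs for which $\eta$ is interlacing. By $(*)$ there are $j_0$ and a ball $\mathcal U$ around $\eta$ such that $\divi_j(\eta')$ is supported in the $\varepsilon$-discs for all $j\ge j_0$ and $\eta'\in\mathcal U$. Since $\mathcal U$ is connected, the degree of $\divi_j(\eta')$ in each disc does not depend on $\eta'$. So the points of $\divi_j(\eta')$ and $\divi_j(\eta)$ can be matched within distance $2\varepsilon$. The finitely many maps with $j<j_0$ are continuous, and equicontinuity follows.

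By Arzel\`a--Ascoli, a subsequence of $\divi_j$ converges uniformly to a continuous $\rho$-equivariant map $\delta:\Pp(V^*)\to\Sym^{n-1}(S^2)$. If $x_j\to x$, then by Theorem \ref{thm:anosov} every accumulation point of $\Pp(\xi_j^k(x_j)^\perp)$ is contained in $X_k(x)$. So Proposition \ref{prop:criterion} applies and $\rho$ is Anosov.

The same inclusion for $k=1$ shows that $\xi_j$ converges uniformly on $S^2$ to the limit map $\xi^1$ of $\rho$. We may assume that the orientations converge too. The zeros of $\eta|_{\xi^1}$ are the points of the support of $\delta(\eta)$, so they are isolated. By uniform convergence, their indices are their multiplicities in $\delta(\eta)$. These are positive and add up to $n-1$. Hence $\xi^1$ is hyperconvex.
\end{proof}

\section{Application to higher higher Teichm\"uller theory}

\noindent It remains to see that the components we have found contain more than conjugates of the model representation. We do this in two ways: by an index computation valid for every polyhedron, and by bending.

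\subsection{The groups $G_n$}
We use the notation of Example \ref{ex:veronese}. Let $S=\Sym^{n-1}\R^2\subset V$, and let $\mathfrak h\subset\mathfrak{gl}_\R(V)$ be the image of $\mathfrak{sl}(2,\C)$. Let $B$ be a non-zero $\SL(2,\C)$-invariant complex bilinear form on $V$ that is real on $S$. Put
\[
\beta=\mathrm{Im}\big(i^{1-n}B\big),\qquad \kappa=i^{n-1}\sigma .
\]
The real form $\beta$ is symplectic for even $n$, and symmetric of signature $(n,n)$ for odd $n$. Let $G_n<\PGL(V)$ be the group preserving $\beta$ up to scale, and let $\g$ be its Lie algebra, which is simple. The group $G_n$ contains $J$ and the image of $\iota$, and these commute in $\PGL(V)$. The map $\kappa$ is an antilinear involution. It lies in $\g$, because
\[
B(\kappa v,w)+B(v,\kappa w)=2i^{n-1}\,\mathrm{Re}\,B(\bar v,w).
\]

The involution $\Ad J$ splits $\g=\g_0\oplus\g_1$ into complex linear and antilinear maps.

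\begin{lemma}\label{lem:lie}
\begin{enumerate}
\item As a real $\mathfrak h$-module, $\g_0$ is the sum of the irreducible modules $\Sym^{2k}\C^2$ with $k<n$ odd. Moreover $H^*(\Gamma,\g_0)=0$.
\item The space of all antilinear maps is $\g_1\oplus J\g_1$. The module $\g_1$ is a real form of the irreducible complex module $V\otimes_\C\overline V$.
\item The subspace $\g_1$ generates $\g$, and $\g_1\oplus J\g_1$ generates $\mathfrak{sl}_\R(V)$.
\item Let $\gamma\in\Isom(\h^3)$ have eigenvalues $1,-1,e^{\pm i\phi}$ on $\R^{3,1}$. Its trace on $\g_1$ is $\sin(n\phi)/\sin\phi$, extended continuously to $\phi=0,\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The algebra $\g_0$ is the complex isometry algebra of $B$, and the decomposition is the Clebsch--Gordan formula. For a closed orientable hyperbolic $3$-manifold, $H^1$ with coefficients in $\Sym^{2k}\C^2$ vanishes for $k\ge1$ (\cite{Rag}). So does $H^0$, and $H^2$ and $H^3$ vanish by duality. The claim for $\Gamma$ follows by restriction to a subgroup of finite index.

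(2) The map $J$ is self-adjoint for $\beta$ and anticommutes with antilinear maps. So it exchanges the skew-adjoint and the self-adjoint antilinear maps. The antilinear maps form the complex module $V\otimes_\C\overline V{}^*\cong V\otimes_\C\overline V$.

(3) If $\mathfrak m$ is the $(-1)$-eigenspace of an involution of a Lie algebra, then $\mathfrak m+[\mathfrak m,\mathfrak m]$ is an ideal. Both algebras are simple.

(4) Let $\mathcal H_k$ be the space of harmonic polynomials of degree $k$ on $\R^{3,1}$. From
\[
\sum_k\tr(\gamma|\mathcal H_k)\,u^k=\frac{1-u^2}{\det(1-u\gamma)}=\frac1{1-2u\cos\phi+u^2}
\]
we see that $\mathcal H_{n-1}$ has the stated traces. By (2), $\g_1$ is isomorphic to $\mathcal H_{n-1}$ or to its twist by the orientation character. So it suffices to check that $\sigma$ has trace $n$ on $\g_1$.

Let $\mathfrak a$ and $\mathfrak b$ be the spaces of $B$-skew-adjoint and $B$-self-adjoint endomorphisms of $S$. Then $\g_1=\mathfrak b\kappa\oplus\mathfrak aJ\kappa$ and $\sigma\kappa\sigma=(-1)^{n-1}\kappa$. The trace is $(-1)^{n-1}(\dim\mathfrak b-\dim\mathfrak a)=n$.
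\end{proof}

\subsection{The dimension of the components}

\begin{theorem}\label{thm:dimension}
Let $n$ be even. The local dimension of $\mathcal T_n(\Gamma)$ at $[\iota|_\Gamma]$ is at least $n\Area(\partial P)/4\pi-C_P$, where $C_P$ does not depend on $n$. If $P$ is right-angled with $f$ faces, it is at least $n(f-4)/2$.
\end{theorem}

\begin{proof}
Put $h^i=\dim H^i(\Gamma,\g)$. By Lemma \ref{lem:lie}, all the cohomology comes from $\g_1$. We have $h^0=h^3=0$ by Borel density and duality.

\smallskip\noindent\underline{\emph{The local dimension is at least $h^1-h^2$.}}
The centralizer $Z$ of $\iota(\Gamma)$ in $G_n$ is finite. We use the Kuranishi model (\cite{GM1,GM2}), constructed by Hodge theory on a finite regular manifold cover of $\h^3/\Gamma$, equivariantly for the deck group and for $Z$. It provides a $Z$-equivariant analytic germ
\[
\Phi:\big(H^1(\Gamma,\g),0\big)\longrightarrow\big(H^2(\Gamma,\g),0\big)
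\]
such that $\Phi^{-1}(0)/Z$ is homeomorphic to a neighbourhood of $[\iota|_\Gamma]$ in $\Hom(\Gamma,G_n)/G_n$.

The element $J\in Z$ acts by $-1$ on both cohomology groups, so $\Phi$ is odd. Suppose $h^1>h^2$. By the Borsuk--Ulam theorem, $\Phi^{-1}(0)$ meets every small sphere about the origin in every subspace of dimension $h^2+1$. By general position, this is impossible for an analytic set of dimension less than $h^1-h^2$.

\smallskip\noindent\underline{\emph{The index.}}
For a finite-dimensional real $\Gamma$-module $W$, equivariant cellular cochains of the tiling give
\[
\chi(W):=\sum_i(-1)^i\dim H^i(\Gamma,W)=\sum_c(-1)^{\dim c}\dim W^{\Gamma_c}.
\]
Here $c$ runs over the cells of $P$, and $\Gamma_c$ is the stabilizer of $c$. Let $\epsilon$ be the orientation character. Since $\g_1$ is self-dual, Poincar\'e duality gives $\chi(\g_1\otimes\epsilon)=-\chi(\g_1)$. Therefore
\[
\chi(\g_1)=\tfrac12\big(\chi(\g_1)-\chi(\g_1\otimes\epsilon)\big)=\sum_c(-1)^{\dim c}a_c,
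\]
where
\[
a_c=\frac1{|\Gamma_c|}\sum_{\gamma\in\Gamma_c,\ \epsilon(\gamma)=-1}\tr(\gamma|\g_1).
\]
We have $a_P=0$. By Lemma \ref{lem:lie}(4), $a_c=n/2$ for faces and edges. Euler's formula then gives
\begin{equation}\label{eq:index}
h^1-h^2=\sum_{v}\Big(\frac n2-a_v\Big)-n ,
\end{equation}
where $v$ runs over the vertices.

Let $R_v$ be the number of reflections in $\Gamma_v$. Their great circles cut the unit sphere at $v$ into $|\Gamma_v|$ congruent triangles. So the face angles of $P$ at $v$ add up to $4\pi R_v/|\Gamma_v|$, and the Gauss--Bonnet formula on $\partial P$ reads
\[
\frac{\Area(\partial P)}{4\pi}=\sum_v\Big(\frac12-\frac{R_v}{|\Gamma_v|}\Big)-1 .
\]
Each reflection has trace $n$ on $\g_1$. The point inversion, if it belongs to $\Gamma_v$, has trace $-n$ because $n$ is even. The other orientation-reversing elements of $\Gamma_v$ have traces bounded independently of $n$. Inserting this in \eqref{eq:index} gives the first bound.

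If $P$ is right-angled, it has $2f-4$ vertices, each with $a_v=(3n-n)/8$. Then \eqref{eq:index} equals $n(f-4)/2$.
\end{proof}

\begin{prop}\label{prop:dense}
For every $n\ge2$, a representation $\Gamma\to G_n$ sufficiently close to $\iota|_\Gamma$ is either conjugate to $\iota|_\Gamma$ or Zariski dense in $G_n$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:lie}, the irreducible summands of $\g$ are pairwise non-isomorphic, and every proper $\mathfrak h$-invariant subalgebra of $\g$ is a sum of summands of $\g_0$.

Let $\rho_j\to\iota|_\Gamma$, and suppose that the Lie algebras $\mathfrak l_j$ of the Zariski closures are proper. They are non-zero, because the $\rho_j$ are faithful for large $j$. Along a subsequence they converge to a proper non-zero subalgebra $\mathfrak l$. It is $\iota(\Gamma)$-invariant, hence $\mathfrak h$-invariant by Borel density.

Each summand of $\g_0$ is closed under taking adjoints for an $\mathrm{SU}(2)$-invariant Hermitian product on $V$. So $\mathfrak l$ is reductive and its centre consists of semisimple elements. The connected group $\SL(2,\C)$ normalizes this centre and therefore centralizes it. As $\g$ has no trivial summand, $\mathfrak l$ is semisimple.

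Any subalgebra close to a semisimple one is conjugate to it by an element close to the identity (\cite{Ric}). We may thus assume that the $\rho_j$ take values in the normalizer $N$ of $\mathfrak l$. Its Lie algebra $\mathfrak n$ is proper and $\mathfrak h$-invariant, so $H^1(\Gamma,\mathfrak n)=0$ by Lemma \ref{lem:lie}(1). By Weil's local rigidity criterion (\cite{Wei}), $\rho_j$ is conjugate to $\iota|_\Gamma$ for large $j$.
\end{proof}

\subsection{Bending}
We finally apply the bending construction of Johnson and Millson (\cite{JM}). Fix $d\ge2$. Stack regular right-angled dodecahedra $Q_0,\dots,Q_d$ in a row, so that each one is the mirror image of the previous one and the two glued faces of each inner $Q_i$ are opposite. Their union $P$ is a compact right-angled polyhedron. Let $\Gamma$ be its reflection group.

\begin{theorem}\label{thm:bending}
Let $n\ge2$, and let $G=G_n$ or $G=\PGL(V)$. There is a continuous family $\rho_t\in\Hom(\Gamma,G)$, $t\in\R^d$, with $\rho_0$ hyperconvex, such that the $\rho_t$ with $t\in(0,\infty)^d$ are Zariski dense in $G$ and pairwise non-conjugate.
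\end{theorem}

\begin{proof}
Let $\mathcal R_i$ be the set of reflections in the faces of $P$ that meet $Q_i$, and let $\Pi_i$ be the plane containing $Q_{i-1}\cap Q_i$. A face meets at most two of the $Q_i$, and they are consecutive. The set $\mathcal R_{i-1}\cap\mathcal R_i$ consists of five reflections in planes orthogonal to $\Pi_i$. The reflections in two adjacent faces always lie in a common $\mathcal R_i$. The group generated by $\mathcal R_i$ contains the reflection groups of two opposite pentagons of $Q_i$, so it is Zariski dense in $\Isom(\h^3)$.

\smallskip\noindent\underline{\emph{The family.}}
A reflection in a plane orthogonal to the plane over $\R\Pp^1$ has the form $z\mapsto g\cdot\bar z$, with $g$ real of determinant $-1$. Its image under $\iota$ is
\[
\Sym^{n-1}(ig)\,\sigma=\Sym^{n-1}(g)\,\kappa,
\]
which commutes with $\kappa$. Conjugating by $\SL(2,\C)$, we get antilinear involutions $\kappa_i\in\g_1$ that commute with the lifts of $\iota(\mathcal R_{i-1}\cap\mathcal R_i)$.

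If $G=G_n$, put $\rho_0=\iota|_\Gamma$. If $G=\PGL(V)$, put $\rho_0(r)=J\iota(r)$ for $r\in\mathcal R_0\cap\mathcal R_1$ and $\rho_0(r)=\iota(r)$ for the other generators, and replace $\kappa_1$ by $J\kappa_1$. This defines a representation, because $\Gamma$ is right-angled and $J$ is an involution of $\PGL(V)$ commuting with $\iota$. In both cases the Veronese map is $\rho_0$-equivariant, so $\rho_0$ is hyperconvex. Also $\kappa_i$ commutes with the lifts of $\rho_0(\mathcal R_{i-1}\cap\mathcal R_i)$. Set
\[
g_0=\mathrm{Id},\qquad g_i=e^{t_1\kappa_1}\cdots e^{t_i\kappa_i},\qquad \rho_t(r)=g_i\rho_0(r)g_i^{-1}\quad\text{for }r\in\mathcal R_i .
\]
This is well defined and respects the Coxeter relations.

\smallskip\noindent\underline{\emph{Zariski density.}}
The Lie algebra $\mathfrak l$ of the Zariski closure of $g_1^{-1}\rho_tg_1$ contains $\mathfrak h$, $\Ad(e^{-t_1\kappa_1})\mathfrak h$ and $\Ad(e^{t_2\kappa_2})\mathfrak h$. Let $0\ne X\in\mathfrak h$ preserve $\Pi_i$. Then $X$ commutes with $J$ and $\kappa_i$, the element $JX$ lies in $\mathfrak h$, and
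\[
\Ad(e^{s\kappa_i})(JX)=\cosh(2s)\,JX+\sinh(2s)\,\kappa_iJX .
\]
Taking $i=2$, we see that $\mathfrak l$ contains a non-zero element of $\g_1$, and hence all of $\g_1$. If $G=\PGL(V)$, taking $i=1$ shows in the same way that $\mathfrak l$ contains $J\g_1$. By Lemma \ref{lem:lie}(3), $\mathfrak l$ is the Lie algebra of $G$.

\smallskip\noindent\underline{\emph{Conjugacy classes.}}
The Zariski closure of the group generated by $\rho_t(\mathcal R_i)$ has Lie algebra $\Ad(g_i)\mathfrak h$. Its commutant is spanned by the identity and $J_i=g_iJg_i^{-1}$. So $\rho_t$ determines the complex structure $J_i$ up to sign, and
\[
|\tr(J_{i-1}J_i)|=2n\cosh(2t_i)
\]
is an invariant of the conjugacy class of $\rho_t$.
\end{proof}

\noindent Together with Theorem \ref{thm:closed}, this proves Theorem \ref{D}.

\end{document}
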